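\documentclass[a4paper,12pt]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb}
\title[No boundary blow-up at critical mass]{Non-explosion on the boundary for the Schr\"odinger equation with critical mass on a plane domain}
\author{Claude}
\date{Autonomous unpublished manuscript}
\numberwithin{equation}{section}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{prop}[lemma]{Proposition}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}[lemma]{Remark}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\R}{\mathbb{R}}
\newcommand{\ls}{\lesssim}
\newcommand{\la}{\lambda}
\newcommand{\eps}{\varepsilon}
\newcommand{\epa}{\eps_\parallel}
\newcommand{\epe}{\eps_\perp}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\rr}{\mathfrak{r}}
\newcommand{\loc}{\mathrm{loc}}
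\newcommand{\dv}{\operatorname{div}}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\pr}[2]{\langle #1,#2\rangle}

\begin{document}

\begin{abstract}
We consider the critical mass solutions of the cubic focusing Schr\"odinger equation which blow up in finite time on a smooth bounded plane domain, with Dirichlet conditions. Banica conjectured that they never concentrate on the boundary, and proved it for a half-plane and for the corner of a sector. We prove the conjecture at every boundary point where the curvature does not vanish to infinite order, and at every point on each side of which it is monotone. It therefore holds for all analytic domains, all domains with positive curvature, and generic smooth domains. The solutions are only supposed to be in the energy space. The proof uses the spectral property of Fibich, Merle and Rapha\"el.
\end{abstract}

\maketitle

\section{Introduction}

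We begin with the equation $i\partial_tu+\Delta u+|u|^2u=0$ on the whole plane. Its solutions conserve the mass $\|u\|_2^2$ and the energy
$$E(u)=\frac12\int|\nabla u|^2-\frac14\int|u|^4 .$$
Let $Q$ be the unique positive radial $H^1$ solution of $\Delta Q+Q^3=Q$ (\cite{Kw}), and set $M=\|Q\|_2^2$. Weinstein's sharp Gagliardo-Nirenberg inequality (\cite{W83}) shows that $E(u)\geq0$ when $\|u\|_2^2\leq M$, and that $H^1$ solutions of mass less than $M$ are global. At the critical mass $M$, the pseudo-conformal image of $e^{it}Q$ blows up at a time $T$ with $\|\nabla u(t)\|_2\approx(T-t)^{-1}$. Merle proved that, up to symmetries, no other $H^1$ solution of this mass blows up in finite time (\cite{M}), and Dodson extended the classification to $L^2$ (\cite{D}). For an inhomogeneous nonlinearity, which breaks the pseudo-conformal symmetry, see \cite{BCD} and \cite{RS}.

Now let $\Omega\subset\R^2$ be a bounded domain of class $C^\infty$, and consider
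$$(S_\Omega)\qquad\left\{\begin{array}{l}
i\partial_tu+\Delta u+|u|^2u=0,\\
u_{|\partial\Omega}=0,\\
u(0)=u_0\in H^1_0(\Omega).
\end{array}\right.$$
There is a unique maximal solution $u\in C([0,T[,H^1_0)$. It conserves mass and energy, and $\|\nabla u(t)\|_2\to\infty$ as $t\to T$ if $T<\infty$ (\cite[\S3.6]{C}). The critical mass is again $M$, and it is reached everywhere inside the domain.

\begin{theorem}[Burq-G\'erard-Tzvetkov \cite{BGT}]\label{bgt}
For every $x_0\in\Omega$, some solution of $(S_\Omega)$ of mass $M$ blows up in finite time at $x_0$, with the rate $(T-t)^{-1}$.
\end{theorem}

Solutions of larger mass which blow up at interior points were constructed by Planchon and Rapha\"el \cite{PR} and by Godet \cite{G}.

Arbitrary blowing-up solutions of mass $M$ were studied by Banica in \cite{B}. She showed that $|u(t)|^2$ tends to $M\delta_{x_0}$ for some $x_0\in\overline\Omega$, called the blow-up point. She also showed that $(T-t)\|\nabla u(t)\|_2\to\infty$ if $x_0\in\partial\Omega$. No blow-up of this speed was known then, and she conjectured that $x_0$ is never on the boundary. She proved this for a half-plane and for the corner of a sector, where the virial identity holds exactly. To our knowledge the question has remained open for every smooth bounded domain, including the disc. The speed by itself is not an obstruction: Martel and Rapha\"el \cite{MaR} have since obtained the rate $|\log(T-t)|/(T-t)$ on $\R^2$ from a collision of several bubbles.

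\bigskip

Our answer involves the curvature $\kappa$ of $\partial\Omega$, counted positively for a disc.

\begin{definition}
Let $\Gamma(\sigma)$, $\sigma\geq0$, be one of the two arcs of $\partial\Omega$ issued from $x_0$, parametrized by length. This arc is tame if, on some interval $[0,\sigma_0]$ with $\sigma_0>0$, its curvature is positive, or nonpositive, or nondecreasing. The point $x_0$ is tame if both arcs are.
\end{definition}

A point is tame as soon as $\kappa$ is monotone on each side of it. At a point which is not tame, $\kappa$ vanishes to infinite order and oscillates infinitely many times.

\begin{theorem}\label{main}
No solution of $(S_\Omega)$ with critical mass blows up in finite time at a tame point of $\partial\Omega$.
\end{theorem}

\begin{corollary}
Suppose that $\partial\Omega$ is real analytic or, more generally, that its curvature has no zero of infinite order. Then the set of blow-up points of the critical mass solutions is exactly $\Omega$.
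\end{corollary}

The corollary follows from Theorems \ref{bgt} and \ref{main}. It covers the domains with positive curvature, and the open dense class of smooth domains whose curvature has only simple zeros. On the way we obtain necessary conditions which are valid at every boundary point.

\begin{theorem}\label{nec}
Let $u$ be a critical mass solution of $(S_\Omega)$ blowing up at a finite time $T$ at a point $x_0\in\partial\Omega$, and let $X(t)=M^{-1}\int x|u(t)|^2dx$.

i) The blow-up rate satisfies $\|\nabla u(t)\|_2\gtrsim|\log(T-t)|/(T-t)$.

ii) The velocity $X'(t)$ has a limit $p_0$ at the time $T$, and $E(u)=M|p_0|^2/8$.

iii) The vector $p_0$ is nonzero and tangent to $\partial\Omega$ at $x_0$.
\end{theorem}

The heart of the paper is ii), which says that all the energy ends up in the translation of the bubble. Once it is known, the center of mass behaves like a billiard ball, and Theorem \ref{main} follows from momentum identities.

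The obstacle to ii) is that radiation cannot leave a bounded domain. It could keep a fixed amount of energy while its mass tends to zero, by being repeatedly absorbed by the bubble and emitted again at higher frequency. We exclude this in three steps. Put $\ell=\log\|\nabla u\|_2$.

First, the total impulse given by the boundary is finite. A virial estimate then controls the local energy of the radiation, with the loss of one factor $\ell$.

Second, the bubble is at a distance at least of order $\ell$ from the boundary, in its own scale. A local smoothing estimate on a ball of this size gains exactly one factor $\ell$. It follows that the bubble and the radiation stop exchanging energy.

Third, the radiation would have to move its energy, unaided, across $\ell$ octaves of frequency. An exact identity, which compares $u$ with its translates in time, shows that it can only cross $o(\ell)$ of them.

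Several tools are borrowed. The correction of the profile at the boundary starts from the projection used for elliptic spikes (\cite{NW}). The energy of the radiation is differentiated as in \cite{RS}. The orthogonality conditions used in the Appendix are those of Merle and Rapha\"el \cite{MR}. The third step is an almost conservation law in the spirit of \cite{CKSTT}, but it needs no Strichartz estimate.

\begin{remark}
We use the spectral property of \cite{MR}, stated below as Theorem \ref{sp}. Its proof in dimension two, due to Fibich, Merle and Rapha\"el \cite{FMR}, is numerically assisted. It is the property on which the log-log theory in the plane rests, and it enters here only through Lemma \ref{LS}.
\end{remark}

\begin{remark}
We do not settle the conjecture at points which are not tame. They form a nowhere dense subset of $\partial\Omega$. The same difficulty is present in the billiard problem: generalized rays are unique when the boundary has no contact of infinite order with its tangents (\cite{MS}), and they can fail to be unique otherwise (\cite{T}).
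\end{remark}

In \S2 we decompose the solution and establish the momentum identity. The virial estimate is proved in \S3, and the radiation is treated in \S4. The proofs of Theorems \ref{nec} and \ref{main} are completed in \S5. The Appendix contains the local smoothing estimate.

\section{Results on general domains}

Let $u$ be a solution of mass $M$ which blows up in finite time. Replacing $u(t)$ by $\overline u(T-t)$, we suppose that it is defined on $]0,t_0]$ and blows up as $t\to0$. We decrease $t_0$ whenever needed, and $o(1)$ refers to $t\to0$. Constants may depend on $u$ and $\Omega$. Functions of $H^1_0$ are extended by zero. We write $f=f_1+if_2$, $\pr fg=\Re\int f\overline g$ and $\langle y\rangle=(1+|y|^2)^{1/2}$.

\subsection{The linearized operator}
The action $\cA(v)=E(v)+\frac12\|v\|_2^2$ has a critical point at $Q$. Its Hessian there is
$$Lf=L_+f_1+iL_-f_2,\qquad L_+=-\Delta+1-3Q^2,\quad L_-=-\Delta+1-Q^2 .$$
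Since $E(Q)=0$, for $f$ bounded in $H^1$ we have
\begin{equation}\label{exp}
2E(Q+f)=\pr{Lf}f+M-\|Q+f\|_2^2+O(\|f\|_{H^1}^3).
\end{equation}
Set $\Lambda=1+y\cdot\nabla$ and $c_0=\|yQ\|_2^2$, and let $\rho$ be the radial $H^1$ solution of $L_+\rho=|y|^2Q$. We recall some classical facts (\cite{W85}, \cite{RS}). One has
$$L_-Q=0,\quad L_+\nabla Q=0,\quad L_+\Lambda Q=-2Q,$$
$$L_-(yQ)=-2\nabla Q,\quad L_-(|y|^2Q)=-4\Lambda Q,$$
and $\pr{\Lambda Q}{|y|^2Q}=-c_0$, $\pr\rho Q=c_0/2$. Thus the real vector space
$$\cN=\operatorname{span}\{iQ,\ \Lambda Q,\ \partial_jQ,\ iy_jQ,\ i|y|^2Q,\ \rho\}$$
satisfies $L\cN\subset i\cN$. Its elements and their derivatives are $O(\langle y\rangle^Ce^{-|y|})$, and $Q\gtrsim\langle y\rangle^{-1/2}e^{-|y|}$. Finally,
\begin{equation}\label{coer}
\pr{Lf}f\geq c\|f\|_{H^1}^2-C\left(\pr{f_1}Q^2+\pr{f_1}{|y|^2Q}^2+|\pr{f_1}{yQ}|^2+\pr{f_2}\rho^2\right).
\end{equation}
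We denote by $\Pi$ the $L^2$ orthogonal projection on $i\cN$. The bracket in \eqref{coer} is $O(\|\Pi f\|_2^2)$.

\subsection{The concentration of the solution}
Set $j=2\Im(\overline u\nabla u)$, and define the center of mass and its velocity by
$$X=\frac1M\int x|u|^2,\qquad p=X'=\frac1M\int j .$$
As in \cite{B}, we use the positivity of the energy after a change of phase. The internal energy
\begin{equation}\label{e}
e(t)=\frac8ME(e^{-ip\cdot x/2}u)=\frac8ME(u)-|p|^2
\end{equation}
is nonnegative. So $p$ is bounded, and $X(t)=x_0+O(t)$ for some point $x_0$.

Given $\gamma\in\R$, $\la>0$ and $\xi\in\R^2$, we write
$$y=\frac{x-\xi}\la,\qquad [f](x)=\frac{e^{i\gamma}}\la f(y),\qquad \Omega_y=\frac{\Omega-\xi}\la,\qquad \ell=\log\frac1\la .$$
Weinstein's lemma (\cite{W86}, see also \cite{B}) states that functions of mass $M$ and bounded energy, whose gradient tends to infinity in $L^2$, can be written $[Q+\eps]$ with $\eps\to0$ in $H^1$.

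Suppose that $[Q+\eps]\in H^1_0(\Omega)$ with $\la$ small, and put $D=\dist(0,\R^2\setminus\Omega_y)$. Then $\eps=-Q$ on a unit ball at distance $D+O(1)$ from the origin. Hence
\begin{equation}\label{wall}
e^{-D}\ls\langle D\rangle^{1/2}\|\eps\|_2 .
\end{equation}
In particular $D\geq0.995\,\ell$ if $\|\eps\|_2\ls\la$.

Let $\chi$ be a smooth cut-off function of $|y|/\ell$, equal to $1$ for $|y|\leq0.98\,\ell$ and to $0$ for $|y|\geq0.99\,\ell$. For $f\in\cN$, the function $(1-\chi)f$ is $O(\la^{0.97})$ in every $H^k$.

\begin{lemma}\label{mod}
There are $C^1$ functions $\gamma,\la,\xi,b,\beta$ of $t$, with $\la\approx\|\nabla u\|_2^{-1}$, such that
$$u=[v],\qquad v=Q+\eps,\qquad \eps=\epa+\epe,\qquad \epa=i\Big(\beta\cdot y-\frac b4|y|^2\Big)Q,$$
$$|b|+|\beta|+\|\epe\|_{H^1}\ls\la .$$
Define the time $s$ by $ds=dt/\la^2$, and set $\rr=\la^2+\la^{0.9}\|\epe\|_2\ls\la^{1.9}$. Then
\begin{equation}\label{modeq}
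\|\Pi\epe\|_2+|\la p-2\beta|+|\gamma_s-1|+\Big|\frac{\la_s}\la+b\Big|+\Big|\frac{\xi_s}\la-2\beta\Big|+|b_s|+|\beta_s|\ls\rr .
\end{equation}
\end{lemma}

\begin{proof}
By Weinstein's lemma and the implicit function theorem, we can impose
$$\pr\epe{\chi f}=0\quad\text{for}\quad f\in\{|y|^2Q,\ y_jQ,\ i\rho,\ i\Lambda Q,\ i\partial_jQ\},$$
since the Jacobian is close to an invertible triangular matrix. The mass gives $2\pr\epe Q=-\|\eps\|_2^2$. We have
\begin{equation}\label{par}
L\epa=i(b\Lambda Q-2\beta\cdot\nabla Q),\qquad \pr{L\epa}\epa=M|\beta|^2+\frac{c_0}4b^2 .
\end{equation}
So \eqref{exp} and \eqref{coer} give $b^2+|\beta|^2+\|\epe\|_{H^1}^2\ls\la^2E(u)$. The bound on $\Pi\epe$ follows. So does the bound on $p$, because $M\la p=-4\int\eps_2\nabla Q+O(\la^2)$.

By \eqref{wall}, $\chi$ is supported in $\Omega_y$. As $u\in C^1(H^{-1})$, the parameters are $C^1$. Let Mod be the sum of the last five terms on the left of \eqref{modeq}. In $\Omega_y$,
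\begin{multline*}
\partial_s\epe=-iL\epe-i(\gamma_s-1)Q+\Big(\frac{\la_s}\la+b\Big)\Lambda Q+\Big(\frac{\xi_s}\la-2\beta\Big)\cdot\nabla Q\\
-i\Big(\beta_s\cdot y-\frac{b_s}4|y|^2\Big)Q+\cdots,
\end{multline*}
where the omitted terms, paired with $\chi f$, are $O(\la^2+\la\,\mathrm{Mod})$. Since $L(if)\in i\cN$, we have $\pr{iL\epe}{\chi f}=O(\rr)$. Differentiating the orthogonality conditions then gives $\mathrm{Mod}\ls\rr$.
\end{proof}

In particular $\la'$ and $\xi'$ are bounded. The next estimates are linear in $e$, which will be essential in \S5. Set
$$d(t)=\dist(X(t),\partial\Omega),\qquad J(t)=\frac1M\int(x-X)\wedge j .$$

\begin{lemma}\label{ext}
For small $t$ we have $e>0$, $X\in\Omega$, $\la\ell\ls d$, $|J|\ls\la e$ and
$$\int_{|x-X|\geq2d}\left(\la^{-2}|u|^2+\la^{-1}|j|+|\nabla u|^2+|u|^4\right)\ls e .$$
\end{lemma}

\begin{proof}
Write $e^{-ip\cdot x/2}u=[Q+\eps]$ with new parameters, such that $\eps_1\perp|y|^2Q,\,yQ$ and $\eps_2\perp\rho$. The new scale is comparable to the old one. By \eqref{exp} and \eqref{coer}, $\|\eps\|_{H^1}\ls\la\sqrt e$. Then \eqref{wall} gives $e>0$ and $D\gtrsim\ell$. It also shows that the $H^1$ norm of $Q$ on $\{|y|\geq3D/2\}$ is $O(\la\sqrt e)$.

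Since $|y|\ls1/\la$ on $\Omega_y$, we have $|X-\xi|\ls\la^2$. So $X\in\Omega$ and $d\sim\la D$, and the exterior estimate follows.

Finally, the factor $e^{-ip\cdot x/2}$ does not change $J$, and it makes the total momentum vanish. Thus $MJ=2\int y\wedge\Im\big((Q+\overline\eps)\nabla(Q+\eps)\big)$. The terms linear in $\eps$ vanish because $Q$ is radial. The quadratic term is supported in $\overline{\Omega_y}$, so it is $O(\la^{-1}\la^2e)$.
\end{proof}

\subsection{Derivatives of momentum type functions}
Let $n$ be the inward unit normal, extended to a smooth compactly supported field on $\R^2$.

\begin{lemma}
The normal derivative $\partial_nu$ belongs to $L^2_\loc(]0,t_0]\times\partial\Omega)$. Let $\nu_t$ be the measure on $\partial\Omega$ with density $\frac2M|\partial_nu(t)|^2$. For any real vector field $Y(t,x)$, smooth in $x$ and $C^1$ in $t$,
\begin{multline}\label{mom}
\frac d{dt}\int Y\cdot j=\int\Big(4\sum_{k,l}\partial_kY_l\,\Re(\partial_k\overline u\,\partial_lu)-|u|^4\dv Y-|u|^2\Delta\dv Y\Big)\\
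+\int\partial_tY\cdot j+M\int_{\partial\Omega}Y\cdot n\,d\nu_t .
\end{multline}
\end{lemma}

\begin{proof}
For a smooth solution of $i\partial_tw+\Delta w=g$ which vanishes on $\partial\Omega$, integration by parts gives the same identity, with the quartic term replaced by $2\pr g{2Y\cdot\nabla w+w\dv Y}$. Take for $w$ the projections of $u$ on the first Dirichlet eigenfunctions. Locally uniformly in time, they tend to $u$ in $H^1_0$, and the corresponding $g$ tend to $-|u|^2u$ in $L^2$. The identity with $Y=n$, applied to their differences, shows that their normal derivatives form a Cauchy sequence in $L^2_\loc$. We can therefore pass to the limit.
\end{proof}

Translations and rotations about $X$ give
\begin{equation}\label{newton}
p'=\int n\,d\nu_t,\qquad e'=-2\int p\cdot n\,d\nu_t,\qquad J'=\int(x-X)\wedge n\,d\nu_t .
\end{equation}

\section{The virial near the boundary}

From now on $x_0\in\partial\Omega$. Then Lemma \ref{ext} gives
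\begin{equation}\label{cusp}
\la\ell\ls d\ls t,
\end{equation}
which proves i) of Theorem \ref{nec}.

\subsection{The impulse of the boundary}
Set $F(t)=\nu_t(\partial\Omega)$.

\begin{lemma}\label{imp}
The function $F$ is integrable on $]0,t_0]$. Consequently $p$ and $e$ have limits $p_0$ and $e_0$ as $t\to0$.
\end{lemma}

\begin{proof}
Choose $Y$ independent of time, equal to $n(x_0)$ near $x_0$, and such that $Y\cdot n\geq1/2$ on $\partial\Omega$. By Lemma \ref{ext}, $\int Y\cdot j$ and the interior terms of \eqref{mom} are bounded. This gives the first claim, and the second follows from \eqref{newton}.
\end{proof}

\subsection{An estimate for the local energy}
We fix a constant $\alpha\in\,]0,1/20]$, depending only on $Q$ and small enough for \eqref{res} below. Let $\chi_1$ be a smooth cut-off function of $|y|/\ell$, equal to $1$ for $|y|\leq\ell/\alpha$ and to $0$ for $|y|\geq2\ell/\alpha$. Set
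$$K(t)=\la^{-2}\left(\|\chi_1\epe\|_{H^1}^2+\|\epe\|_2^2\right)\ls1 .$$
We also fix a smooth radial function $\varphi$ such that
\begin{equation}\label{phi}
\varphi=\tfrac12|x|^2\text{ for }|x|\leq1,\quad \nabla^2\varphi\geq c\langle x\rangle^{-3}\mathrm{Id},\quad |\nabla^k\varphi|\ls\langle x\rangle^{1-k}\ \ (k\geq1).
\end{equation}

\begin{prop}\label{vir}
We have
$$\int_0^{t_0}\Big(\frac K{\la\ell}+\frac{b^2}{\la^3\ell^2}\Big)dt<\infty,\qquad \int_0^t\Big(K+\frac{b^2}{\la^2}\Big)dt'=o(t).$$
\end{prop}

\begin{proof}
Let $R=2\la\ell/\alpha$, $Y=R\,\nabla\varphi((x-\xi)/R)$ and $P=\int Y\cdot j$. We denote by $\mathcal O$ any quantity bounded by $C\la\ell+o(1)K$. For instance $\rr/\la\ls\la+\la^{0.8}K$ is of this type.

On the set $\{|x-\xi|\geq R/2\}$, the functions $Q$ and $\epa$ contribute $O(\la^{10})$. So the integrals over this set of $R^{-2}|u|^2$, $\ell|j|$ and $|u|^4$ are $\mathcal O$. Moreover $\nabla Y\geq\chi_1^2\,\mathrm{Id}$ and $|Y|\ls\la\ell$. The field $\partial_tY+\xi'$ is $O(\ell)$, and it vanishes for $|x-\xi|\leq R$. Therefore \eqref{mom} gives
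$$P'\geq8E(\chi_1u)-M\xi'\cdot p-C\la\ell F+\mathcal O .$$
By \eqref{modeq}, $\xi'\cdot p=4|\beta|^2/\la^2+\mathcal O$.

Next we apply \eqref{exp} to $\chi_1v=Q+\epa+\chi_1\epe+O(\la^{10})$. The mass defect is $\int(1-\chi_1^2)|\epe|^2+O(\la^{10})$, and the cross term $\pr{L\epa}{\chi_1\epe}$ is $O(\la\rr)$. By \eqref{coer} and \eqref{par},
$$8E(\chi_1u)\geq\frac{4M|\beta|^2+c_0b^2}{\la^2}+cK+\mathcal O .$$
Thus
\begin{equation}\label{P}
P'\geq\frac{c_0b^2}{\la^2}+cK-C\la\ell(1+F).
\end{equation}
On the other hand,
$$P=-4\pr{\eps_2}{\Lambda Q}+O(\la^2\ell)=-c_0b+O(\rr+\la^2\ell).$$
So $P=O(\la)$, and the second assertion follows from \eqref{P}, \eqref{cusp} and Lemma \ref{imp}.

Since $\la'=-b/\la+O(\rr/\la)$, we also have $P\la'/\la=c_0b^2/\la^2+\mathcal O$. Hence
$$\Big(\frac P{\la\ell}\Big)'=\frac1{\la\ell}\Big(P'-\Big(1-\frac1\ell\Big)\frac{P\la'}\la\Big)\geq\frac{cK}{\la\ell}+\frac{c_0b^2}{\la^3\ell^2}-C(1+F).$$
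As $P/(\la\ell)$ is bounded, the first assertion follows.
\end{proof}

\section{The energy of the radiation}

This section is devoted to the following result. In view of \eqref{e}, it is assertion ii) of Theorem \ref{nec}.

\begin{prop}\label{e0}
The limit $e_0$ of the internal energy is zero.
\end{prop}

We use the notation
$$\mu=\la^{-2},\qquad \omega=e^{-\alpha\langle y\rangle},\qquad \|f\|_\loc=\|\omega f\|_{H^1},\qquad [\cD f]=(\la^2\partial_t-i)[f].$$
The operator $\cD$ is a derivative at fixed $x$, so it preserves the Dirichlet condition. It satisfies $\partial_s\pr fg=\pr{\cD f}g+\pr f{\cD g}$, and the equation reads $\cD v=-i\cA'(v)$.

By \eqref{coer}, we can fix $C_1$ such that
$$\tilde L=L+C_1\chi\Pi\chi$$
is coercive on $H^1_0(\Omega_y)$, uniformly in $t$. Note that $i(\tilde L-L)$ takes its values in $\chi\cN$. The domains $\Omega_y$ are dilates of $\Omega$ by large factors, so the $H^2$ estimates for the Dirichlet problem on them are uniform.

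\subsection{A profile which vanishes on the boundary}

\begin{lemma}\label{prof}
There are $U\in H^1_0(\Omega_y)$ and a real function $h\in H^1(\R^2)$ with the following properties, where $z=v-U$ and $\Psi=\cD U+i\cA'(U)$.

i) The functions $\cA'(U)$ and $\Psi$ belong to $H^1_0(\Omega_y)$. In $H^1$ norm,
$$U=Q+\epa-h+O(\la^{1.9}),\quad \cA'(U)=\chi L\epa+O(\la^{1.9}),\quad \Psi=\chi f+O(\la^{2.8}),$$
with $f\in\cN$ of size $O(\la^{1.9})$. Also $(1-\Delta)h=(1-\chi)Q^3$ in $\Omega_y$.

ii) We have $\|Qh\|_2+\|\Pi z\|_2\ls\la^{1.9}$, $\|h\|_{H^1}+\|z\|_{H^1}\ls\la$, and
\begin{equation}\label{zK}
\|h\|_{H^1}^2+\|z\|_2^2+\|z\|_{H^1(|y|\leq\ell)}^2+\|z\|_\loc^2\ls\la^2K+\la^{3.8}.
\end{equation}

iii) There is $\tilde f\in\cN$, of size $O(\la^{1.9})$, such that
$$\cD z=-i\tilde Lz+\chi\tilde f+r_1+r_2,\qquad \|\omega^{-1}r_1\|_2\ls\la\|z\|_\loc,\quad \|r_2\|_2\ls\la^{2.8}.$$
In particular $\cD z=-iLz+O(\la^{1.9})$, the error being measured in $L^2$.
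\end{lemma}

\begin{proof}
We construct $U$ as a smooth function of $(\la,\xi,b,\beta)$, for $|b|+|\beta|\ls\la$. Derivatives with respect to these parameters are taken on $[f]$ at fixed $x$, like $\cD$. We write $f=O_*(\la^a)$ if $f$ and all its derivatives by $\la\partial_\la$, $\la\partial_\xi$, $\la\partial_b$, $\la\partial_\beta$ are $O(\la^a)$ in $H^2(\Omega_y)$. By \eqref{modeq}, this implies $\cD f=O(\la^{a+0.9})$ in $H^2$.

Let $h_1\in H^1_0(\Omega_y)$ solve $(1-\Delta)h_1=\Delta(\chi Q)-\chi\Delta Q$, so that
$$(1-\Delta)(\chi Q+h_1)=\chi Q^3 .$$
The source term is $O_*(\la^{0.97})$ and is supported in $|y|\geq0.98\,\ell$. The energy estimate for $1-\Delta$ remains valid with the weight $e^{-0.99\langle y\rangle}$. The derivatives of $h_1$ with respect to the parameters solve equations of the same form. Hence
\begin{equation}\label{h1}
h_1=O_*(\la^{0.97}),\qquad e^{-0.99\langle y\rangle}h_1=O_*(\la^{1.9}).
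\end{equation}
Set $h=(1-\chi)Q-h_1$ and $U_0=\chi(Q+\epa)+h_1$. Then
$$\cA'(U_0)=\chi Q^3+(1-\Delta)(\chi\epa)-|U_0|^2U_0$$
vanishes on $\partial\Omega_y$. By \eqref{h1}, it is equal to $\chi L\epa+O_*(\la^{1.9})$.

Let $\cD_0=-b\la\partial_\la+2\la\beta\cdot\partial_\xi$. We have $\cD_0U_0=\chi(b\Lambda Q-2\beta\cdot\nabla Q)+O_*(\la^{1.9})$. So, by \eqref{par},
$$\Psi_0=\cD_0U_0+i\cA'(U_0)=O_*(\la^{1.9}),\qquad \Psi_0\in H^1_0(\Omega_y).$$
Define $U_1=\tilde L^{-1}(i\Psi_0)=O_*(\la^{1.9})$ and $U=U_0+U_1$. The equation for $U_1$ shows that $\Delta U_1$ belongs to $H^1_0$, with norm $O(\la^{1.9})$. Since $\Psi_0+i\tilde LU_1=0$, we get in $H^1$
$$\Psi=(\cD-\cD_0)U_0-i(\tilde L-L)U_1+O(\la^{2.8}).$$
The first term on the right is a combination of $iU_0$, $\la\partial_\la U_0$, $\la\partial_\xi U_0$, $\partial_bU_0$ and $\partial_\beta U_0$, with coefficients $O(\la^{1.9})$. Each of these functions is within $O(\la^{0.9})$ of $\chi\cN$. This proves i).

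We now have $z=\epe+h+O(\la^{1.9})$ in $H^1$. So \eqref{h1} and \eqref{modeq} give the first bound in ii). To estimate $h$, test its equation against
$$\chi_1\Re v-\chi Q-h_1=h+\chi_1\Re\epe-(1-\chi_1)Q\in H^1_0(\Omega_y).$$
This gives $\|h\|_{H^1}\ls\|\chi_1\epe\|_{H^1}+\la^2$. The rest of ii) follows, because $\omega\leq\la$ where $\chi_1\neq1$.

Finally $\cD z=-iLz-\Psi+N$, where
$$|N|\ls Q\,(|U-Q|+|z|)\,|z|+(|U-Q|+|z|)^2|z| .$$
Since $\|U-Q\|_{H^1}\ls\la$, the Sobolev embeddings give iii).
\end{proof}

\subsection{Almost conservation of the energy of the radiation}
The linearized flow does not conserve $\|z\|_2^2$. We first correct this quantity by a localized quadratic form.

\begin{lemma}\label{W}
There is a symmetric bilinear form $W$ on $L^2(\Omega_y)$ such that $W(z)=W(z,z)$ satisfies
$$W(z)\approx\|z\|_2^2,\qquad \big|W(z)-\|z\|_2^2\big|\ls\|z\|_\loc^2,\qquad |\partial_sW(z)|\ls\la\|z\|_\loc^2+\la^{3.8}.$$
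\end{lemma}

\begin{proof}
All operators are considered as real-linear. For $\sigma\in\R$, let $R_\sigma=(\tilde L+i\sigma)^{-1}$ and $R^0_\sigma=(1-\Delta+i\sigma)^{-1}$, with Dirichlet conditions. Then $R_\sigma^*=R_{-\sigma}$. Pairing the equation $(\tilde L+i\sigma)\phi=g$ with $\phi$ and with $i\phi$, we get
\begin{equation}\label{res}
\langle\sigma\rangle\|R_\sigma g\|_2+\langle\sigma\rangle^{1/2}\|R_\sigma g\|_{H^1}+\|\Delta R_\sigma g\|_2\ls\|g\|_2 .
\end{equation}
Conjugation by $\omega^{\pm1}$ changes the form of $\tilde L$ on $H^1_0$ by $O(\alpha)$. So, for $\alpha$ small, \eqref{res} also holds with the weight $\omega^{\pm1}$ in all the norms. The same is true of $R^0_\sigma$. Define
$$W(f,g)=\frac1\pi\int_0^\infty\pr{(R_\sigma+R_{-\sigma})if}{ig}\,d\sigma .$$
With $R^0_\sigma$ in place of $R_\sigma$, this would be $\pr fg$, by the spectral theorem. Put $V=1-\Delta-\tilde L$, so that $\|\omega^{-1}Vf\|_2\ls\|\omega f\|_2$. Then
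$$W(f,g)=\pr fg+\pr{Bf}g,\qquad \pr{Bf}g=\frac1\pi\int_\R\pr{R_\sigma VR_\sigma^0\,if}{ig}\,d\sigma .$$
By \eqref{res}, $B$ maps $L^2$ to $H^1_0$, and $\|\omega^{-1}Bf\|_2\ls\|\omega f\|_2$. This gives the second estimate, and the upper bound in the first one.

For the lower bound, note that $\pr{R_\sigma g}g=\pr{\tilde LR_\sigma g}{R_\sigma g}\gtrsim\|R_\sigma g\|_{H^1}^2$. Since $R^0_\sigma=R_\sigma-R^0_\sigma VR_\sigma$, this dominates $\|R^0_\sigma g\|_{H^1}^2$, whose integral over $\sigma>0$ is $\frac\pi2\|g\|_2^2$.

Three facts are needed for the derivative.

(a) We have $W(z,i\tilde Lz)=0$. Indeed $R_\sigma i=(\sigma-i\tilde L)^{-1}$ commutes with $i\tilde L$, and $\pr{i\tilde Lf}{ig}+\pr f{i\,(i\tilde Lg)}=0$. This proves the claim for $z\in H^2\cap H^1_0$, and it extends to $H^1_0$ by density.

(b) By \eqref{modeq}, the commutator of $\cD$ and $\Delta$ is $O(\la)\Delta$, and that of $\cD$ and $V$ satisfies the same bound as $\la V$. Differentiating the resolvents and using \eqref{res}, we get $|\pr{(\cD B-B\cD)z}z|\ls\la\|\omega z\|_2^2$.

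(c) For $f\in\cN$ of norm one, $|W(\chi f,z)|\ls\la^{1.9}$. To see this, observe that $L+C_1\Pi+i\sigma$ maps $\cN$ bijectively onto $i\cN$. Let $\phi_\sigma\in\cN$ be the preimage of $if$. Then $\phi_\sigma=O(\langle\sigma\rangle^{-1})$ and $\phi_\sigma+\phi_{-\sigma}=O(\langle\sigma\rangle^{-2})$. By \eqref{res},
$$R_\sigma(i\chi f)=\chi\phi_\sigma+O(\la^{0.9}\langle\sigma\rangle^{-2})\quad\text{in }L^2 .$$
The claim follows from $\|\Pi z\|_2\ls\la^{1.9}$ and $\|z\|_2\ls\la$.

Now $\partial_sW(z)=2W(z,\cD z)+\pr{(\cD B-B\cD)z}z$, and we conclude by Lemma \ref{prof} iii).
\end{proof}

We split the internal energy into a part $\mathcal R$ carried by the radiation and a part $G$ carried by the bubble:
$$I=\mu\big(\cA(v)-\cA(U)-\pr{\cA'(U)}z\big),\qquad \mathcal R=2I-\mu W(z),$$
$$G=\mu\Big(\frac{c_0}4b^2+\|h\|_{H^1}^2+W(z)\Big).$$

\begin{lemma}\label{R}
We have $\frac M4e=G+\mathcal R+o(1)$ and $|\mathcal R'|\ls\la^{-3}\|z\|_\loc^2+\la^{-0.2}$.
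\end{lemma}

\begin{proof}
Taylor's formula gives
\begin{equation}\label{I}
2I=\mu\pr{Lz}z+O(\la).
\end{equation}
Insert $\eps=\epa-h+z+O(\la^{1.9})$ in \eqref{exp}. By Lemma \ref{prof} and \eqref{par}, the cross terms are $O(\la^{2.9})$. Therefore
$$2\la^2E(u)=M|\beta|^2+\frac{c_0}4b^2+\|h\|_{H^1}^2+\pr{Lz}z+O(\la^{2.9}).$$
Since $p=2\beta/\la+o(1)$, the first assertion follows from \eqref{e}.

In the original variables, $I$ is the second order Taylor remainder of $E+\frac\mu2\|\cdot\|_2^2$ between $[U]$ and $u$. For fixed $\mu$, this functional is conserved along $u$ and invariant under changes of phase. Hence
$$I'=\frac{\mu'}2\|z\|_2^2-\la^{-4}\big(\pr{\cA''(U)\cD U}z+\pr{\cA'(U)}{\cD v}\big).$$
Substitute $\cD U=\Psi-i\cA'(U)$ and $\cD v=-i(\cA'(U)+\cA''(U)z+N_2)$, where $|N_2|\ls|U||z|^2+|z|^3$. Since $\cA'(U)\in H^1_0$, the two terms containing both $\cA'(U)$ and $\cA''(U)$ cancel. We are left with
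$$I'=\frac{\mu'}2\|z\|_2^2+\la^{-4}\big(\pr{\cA'(U)}{iN_2}-\pr{\cA''(U)\Psi}z\big).$$
By Lemma \ref{prof}, the first pairing is $O(\la\|z\|_\loc^2+\la^{3.8})$. The second is $O(\la^{3.8})$, because $\cA''(U)=L+O(\la)$ and $L\cN\subset i\cN$. We conclude by Lemma \ref{W} and $|\mu'|\ls\la^{-3}$.
\end{proof}

The term $\la^{-3}\|z\|_\loc^2$ is of order $K/\la$, whereas Proposition \ref{vir} only controls $K/(\la\ell)$. The missing factor comes from the next lemma, proved in the Appendix. Here $B_r$ is the ball of radius $r$ centered at the origin.

\begin{lemma}\label{LS}
Let $r$ be large, and let $f\in L^2(\R,H^1(B_r))$ solve $\partial_sf=-iLf+g$ in $\R\times B_r$. Then
$$\int\|\omega f\|_{H^1(B_{r/4})}^2ds\ls\int\Big(\frac1r\|f\|_{H^1(B_r)}^2+r^3\|g\|_{L^2(B_r)}^2+\|\Pi(\mathbf 1_{B_r}f)\|_2^2\Big)ds,$$
with a constant independent of $r$.
\end{lemma}

\begin{lemma}\label{G}
As $t\to0$, we have $\|z\|_2=o(\la)$ and $\|\nabla[z]\|_2^2\to\frac M4e_0$.
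\end{lemma}

\begin{proof}
On an interval of length $O(\la^{-1/2})$ in the time $s$, the scale $\la$ varies by a factor $1+o(1)$. Multiply $z$ by a cut-off in time adapted to such an interval, and apply Lemma \ref{LS} with $r$ the value of $\ell/2$ at its center.

On $B_r$ we have $\partial_sz=\cD z+O(\la^2\ell)$ in $L^2$. So, by Lemma \ref{prof}, the source $g$ is $O(\la^{1.5})$, the main part coming from the cut-off. The projection term is $O(\la^{1.4})$. The part of $\|z\|_\loc^2$ coming from outside $B_{r/4}$ is $O(\la^{2+a})$, where $a=\alpha/4$.

We multiply by $1/\la$, sum over consecutive intervals, and use \eqref{zK}. For the intervals at the two ends we simply use $\|z\|_\loc\ls\la$. With Lemma \ref{R}, this gives, for $0<t_1<t_2$,
\begin{equation}\label{var}
|\mathcal R(t_2)-\mathcal R(t_1)|\ls\int_{t_1}^{t_2}\Big(\frac K{\la\ell}+\la^{a-1}\Big)dt+\sup_{[t_1,t_2]}\la^{1/2}.
\end{equation}
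By \eqref{zK}, $G\ls K+b^2/\la^2+\la^{1.8}$. So Proposition \ref{vir} implies
$$\int_0^{t_0}\la^{a-1}G\,dt<\infty,\qquad \liminf_{t\to0}G=0 .$$
Suppose that $G$ does not tend to $0$. Then there are $\eta>0$ and intervals, tending to the time $0$, on which $G\geq\eta$ and between whose endpoints $G$ varies by $\eta$. On these intervals $\la^{a-1}\leq\la^{a-1}G/\eta$, so the right-hand side of \eqref{var} tends to $0$. Since $e$ has a limit, this contradicts the first assertion of Lemma \ref{R}.

Thus $G\to0$. Hence $\|z\|_2=o(\la)$ and $2I\to\frac M4e_0$, and we conclude by \eqref{I}.
\end{proof}

\subsection{Comparison of the solution with its translates in time}
For $\delta>0$, set $\tilde u(t')=e^{-i\mu(t)(t'-t)}u(t')$ and
$$S_\delta(t)=\int_t^{t+\delta}\pr{i\partial_{t'}\tilde u(t')}{\tilde u(t')-\tilde u(t)}\,dt',\qquad w=\tilde u(t+\delta)-u(t).$$
One should think of $S_\delta/\delta$ as the energy carried by the frequencies larger than $\delta^{-1/2}$. For fixed $t$, we have $S_\delta(t)/\delta\to0$ as $\delta\to0$, because $u\in C(H^1_0)\cap C^1(H^{-1})$.

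\begin{lemma}\label{shift}
We have
$$S_\delta'(t)=-\frac12\int\big(|u(t+\delta)|^2-|u(t)|^2\big)|w|^2+\frac\delta2\mu'(t)\|w\|_2^2 .$$
\end{lemma}

\begin{proof}
Put $u_-=u(t)$ and $u_+=e^{-i\delta\mu(t)}u(t+\delta)$. By the equation and the conservation laws,
$$S_\delta=\pr{u_+}{iu_-}+\delta\big(\mu M+2E(u)\big)-\frac12\int_t^{t+\delta}\|u\|_4^4\,dt' .$$
The Dirichlet Laplacian is self-adjoint, so
$$\frac d{dt}\pr{u_+}{iu_-}=\int\big(|u_+|^2-|u_-|^2-\delta\mu'\big)\Re(u_+\overline{u_-}).$$
It remains to use $2\Re(u_+\overline{u_-})=|u_+|^2+|u_-|^2-|w|^2$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{e0}]
Suppose that $e_0>0$, and set $m(t)=\|z(t)\|_2^2$. Let $\eta>0$ be small, to be fixed in terms of $e_0$. By Lemma \ref{G}, we may choose $t_1$ arbitrarily small such that
$$0<m\leq\eta^2\la^2\quad\text{and}\quad\|\nabla[z]\|_2^2\geq\frac M5e_0\quad\text{on }]0,2t_1].$$
For $\delta<m(t_1)/\eta$, let $t_\delta$ be the largest time before $t_1$ at which $m=\eta\delta$. For $t\in[t_\delta,t_1]$ we have
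\begin{equation}\label{range}
\delta\leq m(t)/\eta\leq\eta\la(t)^2 .
\end{equation}
So $\la$ is comparable to $\la(t)$ on $[t,t+\delta]$. On this interval write $\tilde u=\tilde U+\tilde Z$, where $\tilde U$ and $\tilde Z$ are $[U]$ and $[z]$ multiplied by $e^{-i\mu(t)(t'-t)}$. We have $|\mu(t')-\mu(t)|\ls1/\la$ and, by Lemma \ref{prof}, $\|\cD U\|_{H^1}\ls\la$. Hence
\begin{equation}\label{slow}
\|\partial_{t'}\tilde U\|_2+\la\|\nabla\partial_{t'}\tilde U\|_2+\|(\partial_{t'}-i\Delta)\tilde Z\|_2+\|(\partial_{t'}-i\Delta)(\omega\tilde Z)\|_2\ls\frac1\la .
\end{equation}

\emph{The value of $S_\delta$ at the time $t_\delta$.} By \eqref{slow} and \eqref{range}, $\|\tilde Z\|_2\ls\sqrt{\eta\delta}$ on $[t_\delta,t_\delta+\delta]$. We expand $S_\delta$, which is quadratic in $\tilde u$. The term in $(\tilde U,\tilde U)$ is $O(\delta^2/\la^2)$. The mixed terms are $O(\delta\sqrt{\eta\delta}/\la)$, after an integration by parts in time for one of them. The term in $(\tilde Z,\tilde Z)$ is
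$$\int_{t_\delta}^{t_\delta+\delta}\|\nabla\tilde Z\|_2^2\,dt'+O\big(\delta\sqrt{\eta\delta}/\la+\eta\delta\big).$$
All the errors are $O(\eta\delta)$. We fix $\eta$ so small that $S_\delta(t_\delta)\geq\frac M6e_0\delta$. As $S_\delta(t_1)=o(\delta)$, for all small $\delta$ we get
\begin{equation}\label{low}
\int_{t_\delta}^{t_1}|S_\delta'|\,dt\geq\frac M8e_0\,\delta .
\end{equation}

\emph{The derivative of $S_\delta$.} Constants may now depend on $\eta$, but not on $t_1$. Let $\delta_*$ be small, $q=\log(1/\delta_*)$, $\delta\in[\delta_*,\sqrt{\delta_*}]$ and $t\in[t_\delta,t_1]$. Duhamel's formula and \eqref{slow} give
\begin{equation}\label{w}
\|w\|_2\ls\|(e^{i\delta\Delta}-1)[z]\|_2+\frac\delta\la,\qquad \|\omega w\|_2\ls\|(e^{i\delta\Delta}-1)[\omega z]\|_2+\frac\delta\la,
\end{equation}
where $\omega$, $[z]$ and $[\omega z]$ are taken at the time $t$. In particular $\|w\|_2^2\ls\delta$. Also $\|\nabla w\|_2+\|\nabla(\omega w)\|_2\ls1$. By Lemma \ref{shift},
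$$|S_\delta'|\ls\int|[Q]|\,|w|^3+\int|[\eps]|\,|w|^3+\|w\|_4^4+\frac{\delta^2}{\la^3}.$$
By the Gagliardo-Nirenberg inequalities, the first term is $O(\la^{-1}\|\omega w\|_2^2)$ and the third is $O(\|w\|_2^2)$. For the second we use $\|[\eps]\|_q\ls\sqrt q\,\|[\eps]\|_{H^1}\ls\sqrt q$, which bounds it by
$$\sqrt q\,\|w\|_{3q/(q-1)}^3\ls\sqrt q\,\|w\|_2^{2-2/q}\ls\sqrt q\,(\|w\|_2^2+\delta^2).$$
The last inequality holds because $\delta^{-1/q}$ is bounded.

For fixed $t$, we integrate these bounds against $d\delta/\delta^2$, over the values of $\delta$ for which $t_\delta\leq t$. These satisfy $\delta\leq m(t)/\eta$. By the spectral theorem,
$$\int_0^\infty\|(e^{i\delta\Delta}-1)f\|_2^2\,\frac{d\delta}{\delta^2}=\pi\|\nabla f\|_2^2\qquad\text{for }f\in H^1_0(\Omega).$$
So \eqref{w} and \eqref{zK} yield
$$\int_{\delta_*}^{\sqrt{\delta_*}}\mathbf 1_{t_\delta\leq t}\,|S'_\delta(t)|\,\frac{d\delta}{\delta^2}\ls\frac{\|z\|_\loc^2+m}{\la^3}+\sqrt q\ls\frac K\la+\sqrt q .$$
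The left-hand side vanishes unless $\la(t)^2\geq\delta_*$, and in that case $\ell\leq q$. We integrate in $t$ and compare with \eqref{low}:
$$\frac M{16}e_0\,q\leq Cq\int_0^{t_1}\frac K{\la\ell}\,dt+C\sqrt q .$$
Divide by $q$ and let $\delta_*\to0$. For $t_1$ small enough, this contradicts Proposition \ref{vir}.
\end{proof}

\section{Blow-up on the boundary}

We now know that $e(t)\to0$. By \eqref{e},
\begin{equation}\label{cons}
e+|p|^2=|p_0|^2,
\end{equation}
and $p_0\neq0$ since $e>0$. For $f\geq0$ we write $f^*(t)=\sup_{]0,t]}f$. A positive bounded function cannot satisfy $f(t)\leq o(1)f^*(t)$, and every contradiction below is of this kind.

\subsection{Necessary condition for blow-up on the boundary}
We first show that the part of the boundary which is far from $X$ contributes little. Set
$$H(t)=\int_{|x-X|\geq4d}|x-X|^2\,d\nu_t .$$

\begin{lemma}\label{far}
We have $\int_0^tH\,dt'=o(e^*(t))$.
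\end{lemma}

\begin{proof}
Use \eqref{mom} with $Y=|x-X|^2\,\theta(|x-X|/d)\,n(x)$, where $\theta\geq0$ is smooth, vanishes on $[0,2]$ and equals $1$ on $[4,\infty[$. The fields $Y$, $\nabla Y$ and $\partial_tY$ are bounded, and $|\nabla^3Y|\ls1/d$. By Lemma \ref{ext}, the interior terms are $O(e)$ and $\int Y\cdot j=O(\la e)$. Thus $\int_0^tH\ls(t+\la(t))\,e^*(t)$.
\end{proof}

Since $X\in\Omega$, we have $p_0\cdot n(x_0)\geq0$. Suppose that the inequality is strict. Then $p(t)\cdot n\geq0$ on a fixed neighborhood of $x_0$ in $\partial\Omega$, and \eqref{newton} gives $e'\leq CH$. Hence $e\leq o(e^*)$, which is impossible. So $p_0$ is tangent to the boundary, and Theorem \ref{nec} is proved.

\subsection{Results of non-explosion}
We now prove Theorem \ref{main}. Let $\Gamma(\sigma)$ be the parametrization of $\partial\Omega$ by length with $\Gamma(0)=x_0$ and $\Gamma'(0)=p_0/|p_0|$. We suppose that the arc $\sigma\geq0$ is tame. With $\tau=\Gamma'$ we have $\tau'=\kappa n$ and $n'=-\kappa\tau$. We orient the plane so that $\tau\wedge n=1$.

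Write $X=\Gamma(\sigma)+d\,n(\sigma)$, and set $k(t)=\kappa(\sigma(t))$. The function $\sigma(t)$ is positive and increasing for small $t$. In the frame $(\tau,n)$ at $\sigma(t)$, let $(p_\tau,p_n)$ be the components of $p$, and $(F_\tau,F_n)$ those of $\int n\,d\nu_t$. Then $\sigma'=p_\tau/(1-kd)$, and \eqref{newton} gives
\begin{equation}\label{ode}
d'=p_n,\qquad p_n'=F_n-\frac{kp_\tau^2}{1-kd},\qquad e'=-2p_\tau F_\tau-2p_nF_n .
\end{equation}
Moreover $d$, $p_n$ and $e$ tend to $0$, and $|(kp_\tau)'|\ls1+F$.

For $x=\Gamma(\sigma+\varsigma)$ near $X$, we have $|\varsigma|+d\ls|x-X|$ and
$$n(x)=n-k\varsigma\tau+O(\varsigma^2),\qquad (x-X)\wedge n(x)=\varsigma+O(|x-X|^2).$$
Since $\int|x-X|^2d\nu_t\leq16d^2F+H$, it follows from \eqref{newton} that
\begin{equation}\label{forces}
F_n=F+O(d^2F+H),\qquad F_\tau=-kJ'+O(d^2F+H).
\end{equation}
We integrate $kp_\tau J'$ by parts, and use $|J|\ls\la e$ together with Lemmas \ref{imp} and \ref{far}. This gives
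\begin{equation}\label{tang}
\int_0^tp_\tau F_\tau\,dt'=O\Big(\int_0^td^2F\,dt'\Big)+o(e^*(t)).
\end{equation}

\emph{Nonpositive curvature.} Suppose that $k\leq0$. By \eqref{ode} and \eqref{forces}, $p_n'\geq-CH$. So, by Lemma \ref{far}, $p_n(t')\leq p_n(t)+e^*(t)$ for $0\leq t'\leq t$. It follows that
$$p_n+e^*\geq0,\qquad d\leq t\,(p_n+e^*).$$
In particular $d^2=o(1)(p_n+e^*)$. Then \eqref{ode}, \eqref{forces} and \eqref{tang} give
$$e(t)\leq\int_0^t(-2p_n+Cd^2)F\,dt'+o(e^*(t))\leq2e^*(t)\int_0^tF\,dt'+o(e^*(t)).$$
The right-hand side is $o(e^*(t))$, a contradiction.

\emph{The transverse energy.} In the other cases $k\geq0$. Set $g=e+p_n^2>0$, so that $d\leq t\sqrt{g^*}$. By \eqref{cons}, $p_\tau^2=|p_0|^2-g$. The term $F_n$ disappears from the derivative of $g$:
$$g'=-2p_\tau F_\tau-2kp_n\big(|p_0|^2+O(g+d)\big).$$
So, by \eqref{tang},
\begin{equation}\label{g}
g(t)=-2|p_0|^2\int_0^tk\,d'\,dt'+o(g^*(t)).
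\end{equation}
After an integration by parts, $f=g+2|p_0|^2kd\geq g$ satisfies
\begin{equation}\label{f}
f(t)=2|p_0|^2\int_0^tk'\,d\,dt'+o(g^*(t)).
\end{equation}

\emph{Positive curvature.} If $\kappa(x_0)>0$, then $d\ls f$ and $k'$ is bounded. So \eqref{f} gives $f\leq o(f^*)$, a contradiction.

\emph{Nondecreasing curvature.} There remains the case where $k(0)=0$ and $k$ is nondecreasing. Then \eqref{g} gives $g^*\ls tk\sqrt{g^*}$. Hence $k>0$ for $t>0$, and
$$g\ls t^2k^2,\qquad d\ls t^2k,\qquad f\ls t^2k^2 .$$
The function $\Theta=f/k^2$ is therefore positive and bounded. We have $2|p_0|^2d\leq\Theta k$ and $g^*\leq\Theta^*k^2$. So \eqref{f} yields
$$f(t)\leq\Theta^*(t)\int_0^tk'k\,dt'+o(1)\,\Theta^*(t)k(t)^2=\Big(\frac12+o(1)\Big)\Theta^*(t)k(t)^2 .$$
Thus $\Theta^*\leq(\frac12+o(1))\Theta^*$. This last contradiction ends the proof of Theorem \ref{main}.

\section{Appendix}

Here we prove Lemma \ref{LS}. We rely on the following result, formulated in \cite{MR}.

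\begin{theorem}[Fibich-Merle-Rapha\"el \cite{FMR}]\label{sp}
For $f\in H^1(\R^2)$, let
$$\mathcal H(f)=\int|\nabla f|^2+\int Q\,(y\cdot\nabla Q)\,(3f_1^2+f_2^2).$$
There is $c>0$ such that, if $f_1$ is orthogonal to $Q$, $\Lambda Q$, $y_jQ$ and $f_2$ is orthogonal to $\Lambda Q$, $\Lambda^2Q$, $\partial_jQ$, then
$$\mathcal H(f)\geq c\int\big(|\nabla f|^2+e^{-|y|}|f|^2\big).$$
\end{theorem}

The form $\mathcal H$ is continuous for the norm on the right. So the inequality holds for every $f$, after subtracting a multiple of the squares of these scalar products.

A virial identity at a single scale does not give the factor $1/r$ in dimension two, because of the low frequencies. We therefore adapt the scale to the frequency.

\begin{proof}[Proof of Lemma \ref{LS}]
Take the Fourier transform in $s$ of $f_1$ and $f_2$, multiply the second one by $\pm i$, and separate real and imaginary parts. By Plancherel's formula, it is enough to consider real solutions of
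\begin{equation}\label{sys}
L_+f_1=\tau f_2+g_1,\qquad L_-f_2=\tau f_1+g_2\qquad\text{in }B_r,
\end{equation}
and to prove, uniformly in $\tau\geq0$, that
$$\|\omega f\|_{H^1(B_{r/4})}^2\ls\cE:=\frac1r\|f\|_{H^1}^2+r^3\|g\|_2^2+\|\Pi(\mathbf 1_{B_r}f)\|_2^2 .$$
Norms and integrals are taken on $B_r$.

\emph{Choice of the weight.} Let $k=\sqrt{(\tau-1)_+}$ and
$$A=\frac{A_0}{\min(1,\max(k,r^{-1/2}))},$$
where $A_0$ is a large constant. We take $r$ large in terms of $A_0$, so that $A\leq r/4$. Only the constants denoted by $C_0$ may depend on $A_0$. Let $\theta$ be a cut-off equal to $1$ on $B_{r/4}$ and supported in $B_{r/2}$. With $\varphi$ as in \eqref{phi}, set
$$Y=\theta A\,\nabla\varphi(y/A),\qquad Z=Y\cdot\nabla+\tfrac12\dv Y,\qquad \psi=\theta\langle y/A\rangle^{-3},$$
$$N(f)=\int\psi|\nabla f|^2+\int_{B_1}|f|^2 .$$
The operator $Z$ is skew-symmetric, and it equals $\Lambda$ on $B_A$. Hardy's inequality in the radial variable gives $\int_{B_{r/4}}\langle y\rangle^{-5}|f|^2\ls N(f)$. Hence
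$$\|\omega f\|_{H^1(B_{r/4})}^2\ls N(f),\qquad \int e^{-|y|/4}|f|^2\ls N(f)+\cE,$$
and it suffices to show that $N(f)\leq C_0\cE$.

\emph{The virial identity.} Let $\tilde f=f+a_1\Lambda Q+ia_2Q$, with real $a_1,a_2$ chosen so that
$$\pr{\tilde f_1}{ZQ}=\pr{\tilde f_2}{Z\Lambda Q}=0 .$$
This is possible since $\pr Q{\Lambda^2Q}=-\|\Lambda Q\|_2^2$, and it gives $a_1^2+a_2^2\ls N(f)+\cE$. Pairing $\tilde f$ with $|y|^2Q$ and with $i\rho$, we also get $a_1^2+a_2^2\ls N(\tilde f)+\cE$. So $N(f)+\cE\approx N(\tilde f)+\cE$.

The function $\tilde f$ solves \eqref{sys} up to a multiple of $Q$ in the first equation and a multiple of $\Lambda Q$ in the second. We pair these equations with $Z\tilde f_1$ and $Z\tilde f_2$, and add. The extra terms vanish by the choice of $a_1$ and $a_2$, and the terms in $\tau$ cancel. Therefore
\begin{multline}\label{svir}
\int\sum_{i,l}\partial_iY_l\,\Re\big(\partial_i\overline{\tilde f}\,\partial_l\tilde f\big)+\int Q\,(Y\cdot\nabla Q)(3\tilde f_1^2+\tilde f_2^2)\\
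=\frac14\int|\tilde f|^2\Delta\dv Y+\pr g{Z\tilde f}.
\end{multline}
The last term is $O(\cE)$. Let $\mathcal C=B_{r/2}\setminus B_{r/4}$. By \eqref{phi},
$$\nabla Y=\theta\,\nabla^2\varphi(y/A)+O(A/r)\mathbf 1_{\mathcal C},\qquad |\Delta\dv Y|\ls A^{-2}\psi+Ar^{-3}.$$

We claim that $\frac Ar\int_{\mathcal C}|\nabla\tilde f|^2\leq C_0\cE$. This is clear if $k\geq1$, since then $A=A_0$. If $k\leq1$, pair \eqref{sys} with $f$ multiplied by a cut-off around $\mathcal C$. This gives
$$\int_{\mathcal C}|\nabla f|^2\ls(k^2+r^{-2})\|f\|_2^2+\|g\|_2\|f\|_2,$$
and the claim follows from $A(k^2+r^{-2})\ls A_0$.

\emph{Use of the spectral property.} Let $\zeta$ be a cut-off function of $|y|/A$, equal to $1$ on $B_{A/2}$ and supported in $B_A$. For any $\vartheta\in\,]0,1[$,
$$\theta\,\nabla^2\varphi(y/A)\geq\big((1-\vartheta)\zeta^2+c\vartheta\psi\big)\mathrm{Id}.$$
Denote by $\cE'$ any quantity bounded by a constant times
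$$A^{-2}\int\psi|f|^2+A^{-2}N(f)+C_0\cE .$$
The right-hand side of \eqref{svir} is of this type. The left-hand side is at least
$$(1-\vartheta)\mathcal H(\zeta\tilde f)-C\vartheta\int e^{-|y|}|\zeta\tilde f|^2+c\vartheta\int\psi|\nabla\tilde f|^2-\cE' .$$
For $\zeta\tilde f$, the squares of the scalar products in Theorem \ref{sp} are $O(e^{-A/4}N(f)+\cE)$. For $\pr{\zeta\tilde f_1}{\Lambda Q}$ and $\pr{\zeta\tilde f_2}{\Lambda^2Q}$, this comes from the choice of $a_1$ and $a_2$. For the others, it comes from the term $\Pi(\mathbf 1_{B_r}f)$ in $\cE$, from parity, and from $\pr Q{\Lambda Q}=0$. We fix $\vartheta$ small and then take $A_0$ large. Theorem \ref{sp} gives
\begin{equation}\label{N}
N(f)\ls A^{-2}\int\psi|f|^2+C_0\cE .
\end{equation}

\emph{The lower order term.} If $k\leq r^{-1/2}$, then $A^{-2}\leq1/r$ and the proof is complete. Otherwise $k\geq A_0/A$. The functions $f_\pm=f_1\pm f_2$ satisfy
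$$(-\Delta-k^2)f_+=O(Q^2|f|+|g|),\qquad (-\Delta+2+k^2)f_-=O(Q^2|f|+|g|).$$
Multiply these equations by $\psi f_\pm$, and use $|\Delta\psi|\ls A^{-2}\psi+r^{-2}$. We obtain
$$k^2\int\psi|f|^2\ls N(f)+A^{-2}\int\psi|f|^2+\cE .$$
For $A_0$ large, this implies $A^{-2}\int\psi|f|^2\ls A_0^{-2}(N(f)+\cE)$. Inserting this in \eqref{N} and increasing $A_0$ once more, we get $N(f)\leq C_0\cE$.
\end{proof}

\end{document}
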